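\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\fp{{\mathfrak p}}
\def\Fpbar{\overline{\mathbb F}_p}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Approximation on abelian varieties]
{Faltings' approximation theorem and Lang's conjecture in finite characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} Over a number field, Faltings showed that a rational
point of an abelian variety cannot be very close to a subvariety that does not
contain it, and deduced Lang's conjecture on integral points. In finite
characteristic both statements fail for isotrivial varieties, and they were known
for sufficiently general ordinary ones. We prove both for every abelian variety
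with no isotrivial factor, with a power saving. Over a global function field we
find the best exponent. It is a rational number between $1/2$ and $1$, given by
the Newton slopes, and it equals $1$ only when there is an isotrivial factor. We
also bound approximation on curves by algebraic points of bounded degree.

\setcounter{section}{-1}
\section{Approximation exponents on abelian varieties}

0.0 Let $k$ be a finite or algebraically closed field of characteristic $p>0$,
and let $K$ be the function field of a smooth projective geometrically connected
curve $C$ over $k$. Fix a place $v$, with completion $K_v$, valuation ring
$\cO_v$ and uniformizer $t\in K$. Let $A$ be an abelian variety of dimension
$g\geq1$ over $K$, and $h$ the N\'eron--Tate height of a symmetric ample line
bundle. We say that $A$ has an {\em isotrivial factor} if a non-zero abelian
subvariety of $A_{\overline K}$ is isogenous to one defined over $\overline k$.

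For a closed subscheme $X\subset A$, extend $A$ to a projective $\cO_v$-scheme
and $X$ to its closure. The local height $\lambda_X(P)$ is the largest $m$ such
that $P$ lies on $X$ modulo $t^m$. Up to bounded functions it is independent of
the model, increases with $X$, is subadditive for unions and commutes with
pull-back [Si]. Liouville's argument gives
$$\lambda_X(P)\ll 1+h(P)\qquad (P\in A(K),\ P\notin X).$$
The question is whether $h(P)$ can be replaced by something smaller.

0.1 Over number fields, Faltings [F] proved that
$\lambda_X(P)\leq\epsilon h(P)+O(1)$. This is the analogue of Roth's theorem for
$A$, and it is what Vojta's conjecture [Voj] predicts at one place. It implies
Lang's conjecture that an affine open subset of $A$ has finitely many integral
points. For function fields of characteristic zero, see [BV1] and [Bu].

In characteristic $p$, Faltings' bound fails for the same reason as Roth's does
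in Mahler's example [M]. If $A$ is defined over ${\mathbb F}_q$ and $P$ is a
non-constant point reducing to $0$ at $v$, then Frobenius multiplies both $h(P)$
and $\lambda_0(P)$ by $q$. Kim, Thakur and Voloch [KTV] proposed, for curves,
that deformation theoretic conditions should restore Vojta's inequality, and that
weaker conditions should give a hierarchy of exponents. They worked with the rank
of the Kodaira--Spencer (KS) map, and noted that deformations of higher order
might be needed. We carry out this program for abelian varieties.

The previous results are due to Voloch. He treated elliptic curves in [V1]. In
[V2], using work of Hrushovski [H, \S6], he obtained $\lambda_X\ll 1+h^{1/2}$, and
hence Lang's conjecture, when $A$ is ordinary, has no isotrivial factor, and has
finitely many $p$-power torsion points over the separable closure $K^s$. Criteria
for the last condition were found by R\"ossler [R] and D'Addezio [D], but Helm
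[He] showed that it can fail. As far as we know, the general case has remained open.

0.2 We remove all the hypotheses except the necessary one.

\begin{thm}
Suppose that $A$ has no isotrivial factor. For every closed subscheme
$X\subset A$ and every place $v$,
$$\lambda_X(P)\ll 1+h(P)^{g^2/(g^2+1)}\qquad (P\in A(K),\ P\notin X).$$
\end{thm}

\begin{thm}
Let $R$ be a finitely generated domain of characteristic $p$, with fraction
field $L$. Let $A$ be an abelian variety over $L$ such that no non-zero abelian
subvariety of $A_{\overline L}$ is isogenous to one defined over $\Fpbar$. Then
an affine open subset of $A$, embedded as a closed subvariety of
${\mathbb A}^N_L$, has only finitely many points with coordinates in $R$. The
same holds for the $S$-integers of $K$, for any finite set $S$ of places, if
$A/K$ has no isotrivial factor.
\end{thm}

An abelian variety whose KS map has maximal rank has no isotrivial factor (8.0),
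so both theorems apply to it.

0.3 For finite $k$ we find the true exponent. Suppose first that
$A_{\overline K}$ is simple, and let $Z$ be the centre of
$\End(A_{\overline K})\otimes{\mathbb Q}$. The primes $\fp$ of $Z$ above $p$ split
the $p$-divisible group of $A_{\overline K}$, up to isogeny, into a product
$\prod G_\fp$. Let $n_\fp$ be the height of $G_\fp$ and $s_\fp$ its largest slope,
normalized so that $\mu_{p^\infty}$ has slope $1$. Put
$$\theta(A)=\frac{g}{\sum_\fp n_\fp s_\fp}.$$
In general let $\theta(A)$ be the maximum of $\theta$ over the simple factors of
$A_{\overline K}$.

\begin{thm}
Let $k$ be finite.

(1) If $A$ has an isotrivial factor, then $\theta(A)=1$. Otherwise
$1/2\leq\theta(A)\leq g^2/(g^2+1)$.

(2) If $A$ has no isotrivial factor, Theorem 1 holds with the exponent $\theta(A)$.

(3) For any $A$, after a suitable finite extension of $K$, we have at every place
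$$\max\{\lambda_0(P): 0\neq P\in A(K),\ h(P)\leq T\}\asymp T^{\theta(A)}
\qquad(T\to\infty).$$
\end{thm}

0.4 The new part of the argument is the case $X=\{0\}$, in sections 1--4. We show
that the abelian parts of the jet schemes of $A$ have bounded height. From this
we deduce that every rational point very close to $0$ comes from a very
inseparable endomorphism. The passage to general $X$ in section 5 follows
Hrushovski and Voloch.

\section{Jets and deformations}

1.0 In sections 1--4 the field $k$ is finite. In sections 1--3 we fix a prime
$\ell\geq3$ different from $p$, and assume that $\mu_\ell\subset K$ and
$A[\ell]\subset A(K)$. Then $A$ has semistable reduction. Let $U=C\setminus S$ be
an affine open set where the reduction is good. Isotrivial factors are allowed.

Write $\phi$ for the absolute Frobenius and $q=p^n$. For an abelian variety $B/K$,
let $B^{(q)}$ be its pull-back by $\phi^n$. We have the Frobenius
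$F^n:B\to B^{(q)}$, with kernel $B[F^n]$, and the Verschiebung $V^n:B^{(q)}\to B$.
Let $\cB$ be the N\'eron model over $C$, and $\omega_B$ the dual of $\Lie\cB$.
For $Q\in B(K_v)=\cB(\cO_v)$, let $\lambda(Q)$ be the largest $m$ with
$Q\equiv0\bmod t^m$. This is $\lambda_0(Q)+O(1)$. Homomorphisms do not decrease
$\lambda$, and the sets $\{\lambda\geq m\}$ are open subgroups of the compact
group $B(K_v)$.

1.1 Let $J_n$ be the Weil restriction of $A$ along the finite morphism
$\phi^n:\Spec K\to\Spec K$. Thus $\Hom_K(Y,J_n)=\Hom_K(Y^{(q)},A)$ for
$K$-schemes $Y$. This is the jet scheme of $A$ of order $q-1$, up to a Frobenius
twist. The isogeny $V^n$ corresponds to a homomorphism $A\to J_n$ with finite
kernel of $p$-power order. Let $B_n\subset J_n$ be its image, an abelian variety
isogenous to $A$. The inclusion corresponds to an isogeny $\chi_n$, and we define
$\psi_n$ by
$$\chi_n:B_n^{(q)}\to A,\qquad \psi_n=\chi_n\circ F^n:B_n\to A.$$
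These varieties are familiar from work on the Mordell--Lang conjecture; see [BV2]
and [BD]. They reflect the higher order deformations of $A$. For instance
$\psi_n=F^n$ if $A$ is constant, while $\psi_n=p^n$ for an elliptic curve with
non-zero KS map.

1.2 We need three formal properties.

(a) No non-trivial subgroup scheme $H\subset B_n$ satisfies $\chi_n(H^{(q)})=0$,
and the map $\Lie B_n\to\phi^n_*\Lie A$ adjoint to $d\chi_n$ is injective. Both
hold because $B_n\to J_n$ is a closed immersion.

(b) We have $p^nA(K)\subset\psi_n(B_n(K))$, because the composite
$A\to B_n\to A$ is $V^nF^n=p^n$.

(c) We have $A(K)\cap\psi_n(B_n(K_v))=\psi_n(B_n(K))$. Indeed $t$ is a $p$-basis
of both $K'=K$ and $K'=K_v$, so the relative Frobenius of $\Spec K'$ over $K$ is
an isomorphism. This identifies $J_n(K')$ with $A(K')$, and the inclusion of
$B_n(K')$ with $\psi_n$. A $K$-point of $J_n$ which lies in $B_n(K_v)$ lies in
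$B_n(K)$.

\section{A height inequality for jets}

2.0 The degrees of the isogenies $A\to B_n$ are in general unbounded.
Nevertheless:

\begin{thm}
The varieties $B_n$, $n\geq0$, fall into finitely many isomorphism classes over $K$.
\end{thm}

Harder--Narasimhan filtrations have been used in [R] and [Y] to construct
inseparable isogenies; see also [KYZ] for modifications of Dieudonn\'e crystals,
and [P] for the existence of some member of small height in an isogeny class. Our
method is of this kind, but we must bound the height of specified members. We
recall three known results.

(A) Let $B/K$ be semistable, with good reduction on $U$. Then
$H^1_{dR}(\cB_U/U)$ extends canonically to a vector bundle $\cH_B$ on $C$, with an
exact sequence
$$0\to\omega_B\to\cH_B\to\Lie\cB^\vee\to0,$$
where $\cB^\vee$ is the N\'eron model of the dual. The bundle is contravariant in
$B$, we have $\cH_{B^{(p)}}=\phi^*\cH_B$, and the Gauss--Manin connection $\nabla$
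maps $\cH_B$ to $\cH_B\otimes\Omega^1_C(S)$. See [MM, I.5], [FC, Ch.~VI] and
[KT, \S\S4--5]. In particular Frobenius and Verschiebung give maps
$F:\phi^*\cH_B\to\cH_B$ and $V:\cH_B\to\phi^*\cH_B$.

(B) Let $\Lambda$ be a $p$-adically complete smooth lift of $\cO(U)$ to $W(k)$,
and $\sigma$ a lift of $\phi$. A Dieudonn\'e module is a finite projective
$\Lambda$-module $M$ with a topologically quasi-nilpotent connection and horizontal
maps $F:\sigma^*M\to M$, $V:M\to\sigma^*M$ whose composites are $p$. By de Jong
[dJ, Main Theorem 1 and \S2], the Dieudonn\'e functor is an anti-equivalence from
$p$-divisible groups over $U$ to Dieudonn\'e modules. It commutes with Frobenius
pull-back, and the module $M_B$ of $\cB_U[p^\infty]$ reduces modulo $p$ to
$\cH_B|_U$, compatibly with $\nabla$, $F$, $V$ [BBM].

(C) There are only finitely many abelian varieties $B/K$ of dimension $g$ with
$B[\ell]\subset B(K)$ and $\deg\omega_B$ below a given bound. This is the
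finiteness theorem of Zarhin and Moret-Bailly; see [MB, Ch.~XI--XII] and [FC, V.4].
No polarization is needed, since $(B\times B^\vee)^4$ is principally polarizable
and has finitely many direct factors up to isomorphism [Mi, \S\S16, 18].

2.1 Let $g_C$ be the genus of $C$. For a vector bundle $E$ on $C$, let
$\mu_{\min}(E)$ and $\mu_{\max}(E)$ be its extreme Harder--Narasimhan slopes. For
$m\geq0$,
\begin{equation}
\begin{split}
\mu_{\min}(\phi^{m*}E)&\geq p^m(\mu_{\min}(E)-2g_C),\\
\mu_{\max}(\phi^{m*}E)&\leq p^m(\mu_{\max}(E)+2g_C).
\end{split}
\end{equation}
Indeed, twist $E$ by a line bundle so that $2g_C-1<\mu_{\min}(E)\leq2g_C$. Then
$E$ is globally generated, and so is $\phi^{m*}E$. This gives the first
inequality, and the second is its dual.

2.2 {\bf Proof of Theorem 4:} Fix $b\geq1$ with $b\geq2g_C+\deg S$ and
$\mu_{\min}(\cH_A)\geq-b$. Let $B=B_n$. The bundle $\cH_B$ has at most $2g$ slopes.
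So there is $a=(3p)^jb$, with $0\leq j\leq2g$, such that no slope lies in
$[-3pa,-a)$. The Harder--Narasimhan filtration gives an exact sequence of bundles
$$0\to\cH'\to\cH_B\to\cQ\to0,$$
where the slopes of $\cH'$ are $\geq-a$ and those of $\cQ$ are $<-3pa$. We show
that $\cQ=0$.

By (1), the slopes of $\phi^*\cH'$ are $\geq-2pa$, and those of every
$\phi^{m*}\cQ$ are $<-a$. The slopes of $\cQ\otimes\Omega^1_C(S)$ are also $<-a$.
Hence the four $\cO_C$-linear maps
$$\cH'\to\cQ\otimes\Omega^1_C(S),\qquad \phi^*\cH'\to\cQ,\qquad
\cH'\to\phi^*\cQ,\qquad \cH_A\to\phi^{n*}\cQ,$$
induced by $\nabla$, $F$, $V$ and $\chi_n^*$ respectively, are all zero.

Let $M'$ be the kernel of $M_B\to\cQ|_U$. It is projective, because $\cQ|_U$ has
projective dimension at most one over $\Lambda$, and $pM_B\subset M'\subset M_B$.
Since $\sigma$ is flat, $\sigma^{m*}M'$ is the kernel of
$\sigma^{m*}M_B\to\phi^{m*}\cQ|_U$. The vanishing of the first three maps shows that
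$M'$ is a Dieudonn\'e submodule. By (B), its inclusion comes from an isogeny
$f:\cB_U[p^\infty]\to G'$. The vanishing of the fourth map shows that
$\chi_n^*M_A\subset\sigma^{n*}M'$. So, by (B) again, the map of $p$-divisible groups
induced by $\chi_n$ factors through $f^{(q)}$. Thus $\chi_n$ kills $H^{(q)}$, where
$H\subset B$ is the generic fibre of $\ker f$. By 1.2(a), $H$ is trivial. Hence $f$
is an isomorphism and $\cQ=0$.

It follows that $\mu_{\min}(\cH_B)\geq-(3p)^{2g}b$. As $\Lie\cB^\vee$ is a quotient
of $\cH_B$,
$$\deg\omega_{B^\vee}\leq g(3p)^{2g}b,$$
and this bound is independent of $n$. The $\ell$-torsion of $B^\vee$ is rational,
since $B[\ell]\cong A[\ell]$ and $\mu_\ell\subset K$. By (C) there are finitely many
possibilities for $B^\vee$, and so for $B$. \qed

\section{Points near the origin}

3.0 An endomorphism $\alpha$ which kills $A[F^n]$ factors through $F^n$, and $F^n$
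raises formal coordinates to the $q$-th power. Therefore
\begin{equation}
\lambda(\alpha P)\geq q\,\lambda(P).
\end{equation}
The next theorem says that all good approximations to $0$ arise in this way.

\begin{thm}
There are positive integers $c$ and $N$ with the following property. If $n\geq0$
and $P\in A(K)$ satisfies $\lambda(P)\geq cp^n$, then $P\in\psi_n(B_n(K))$.
Moreover $NP=\alpha P_1$ for some $P_1\in A(K)$ and some $K$-isogeny
$\alpha:A\to A$ which kills $A[F^n]$.
\end{thm}

3.1 We first show that near $0$ the map $\psi_n$ multiplies $\lambda$ by no more
than about $q$.

{\bf Claim:} There is an integer $c_1\geq1$, independent of $n$, such that
$$\lambda(\psi_nQ)\leq q(\lambda(Q)+c_1)
\qquad\text{for all } Q\in B_n(K_v)\text{ with }\lambda(Q)\geq c_1.$$

{\bf Proof:} Put $B=B_n$. By the N\'eron property, $\chi_n$ extends to
$\phi^{n*}\cB\to\cA$. The adjoint of its differential is a map of bundles
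$$u:\Lie\cB\to\phi^n_*\Lie\cA,$$
which is injective by 1.2(a). Let $E$ be the saturation of its image. Since
$\phi_*$ preserves $h^0$, Riemann--Roch gives
$$\deg E\leq h^0(E)+g(g_C-1)\leq h^0(\Lie\cA)+g(g_C-1).$$
By Theorem 4, $\deg\Lie\cB$ takes finitely many values. So the torsion subsheaf
$E/u(\Lie\cB)$ of the cokernel of $u$ has bounded length. Choose $c_1$, independent
of $n$, so that $t^{c_1-1}$ kills its stalk at $v$.

Take formal coordinates for $\cB$ and $\cA$ along the zero sections over $\cO_v$.
For $x\in\cO_v^g$, write $x^q=(x_1^q,\dots,x_g^q)$ and $v(x)=\min v(x_i)$. The map
$\chi_n$ is given by power series over $\cO_v$, with linear part $\Phi$, say. Then
$\psi_n(x)=\chi_n(x^q)$ and $u(x)=\Phi x^q$, where $t$ acts on the target of $u$ as
multiplication by $t^q$.

Suppose that $x\neq0$ and $v(\Phi x^q)\geq q(v(x)+c_1)$. Then
$u(x)=t^{v(x)+c_1}\cdot z$ for some $z$, which is torsion in the cokernel. So
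$t^{c_1-1}\cdot z=u(x')$ with $x'\in\cO_v^g$. This gives $x=t^{v(x)+1}x'$, which is
absurd. Hence $v(\Phi x^q)<q(v(x)+c_1)$. If $v(x)\geq c_1$, the non-linear terms of
$\chi_n(x^q)$ have valuation at least $2qv(x)\geq q(v(x)+c_1)$. Therefore
$v(\psi_n(x))=v(\Phi x^q)$, and the claim follows. \qed

3.2 {\bf Claim:} Let $B/K$ be an abelian variety and $m,r\geq1$. There is $r'$ such
that every $Q\in B(K)$ with $\lambda(Q)\geq r'$ can be written as $mQ_1$, with
$Q_1\in B(K_v)$ and $\lambda(Q_1)\geq r$.

{\bf Proof:} The subgroup $mB(K_v)$ is compact, hence closed. As $B(K)/mB(K)$ is
finite, the points of $B(K)$ outside $mB(K_v)$ lie in finitely many non-trivial
cosets of it. So they stay away from $0$. Next, the image under $m$ of
$\{\lambda\geq r\}$ is a closed subgroup of finite index in $mB(K_v)$, and so is open
in $mB(K_v)$. Thus it contains every point of $B(K)$ close enough to $0$. \qed

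3.3 {\bf Proof of Theorem 5:} By Theorem 4 there is an integer $N_1\geq1$ such that
$\lambda(N_1Q)\geq c_1$ for all $n$ and all $Q\in B_n(K_v)$. Choose $r\geq1$ so that
no non-zero point of the finite group $A(K_v)[N_1p]$ has $\lambda\geq r$. By
Theorem 4 again, we can choose $r'$ for which 3.2 holds with $m=N_1p$ for all the
$B_n$. Put $c=\max(r,c_1+r')$.

Suppose that $\lambda(P)\geq cq$ and $P\notin\psi_n(B_n(K))$. By 1.2(b), after
replacing $P$ by a suitable $p^jP$, we may also assume that $pP=\psi_nQ$ with
$Q\in B_n(K)$. By 3.1,
$$cq\leq\lambda(N_1pP)=\lambda(\psi_n(N_1Q))\leq q(\lambda(N_1Q)+c_1),$$
so $\lambda(N_1Q)\geq r'$. By 3.2, $N_1Q=N_1pQ_1$ with $Q_1\in B_n(K_v)$ and
$\lambda(Q_1)\geq r$. The point $P-\psi_nQ_1$ is killed by $N_1p$ and has
$\lambda\geq r$, so it is zero. Now 1.2(c) gives $P\in\psi_n(B_n(K))$, a
contradiction.

Finally, Theorem 4 gives an $N$ such that for each $n$ there are isogenies
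$f:A\to B_n$ and $f':B_n\to A$ with $ff'=N$. If $P=\psi_nQ$, take $\alpha=\psi_nf$
and $P_1=f'Q$. Then $NP=\alpha P_1$, and $f(A[F^n])\subset B_n[F^n]\subset\ker\psi_n$.
\qed

\section{The exponent hierarchy}

4.0 We now prove parts (1) and (3) of Theorem 3, together with the bound
\begin{equation}
\lambda(P)\ll1+h(P)^{\theta(A)}\qquad(0\neq P\in A(K)).
\end{equation}
It suffices to prove (3) over a finite extension of $K$. An isogeny does not
decrease $\lambda$, and changes $h$ by a bounded factor. So we may treat the simple
factors of $A_{\overline K}$ separately, and replace each by an isogenous variety.

We therefore assume that $A_{\overline K}$ is simple, that all its endomorphisms are
defined over $K$, and that $\cO=\End A$ contains the ring of integers $\cO_Z$ of $Z$.
We also assume the conditions of 1.0, and that $A(K)$ is infinite. Then
$D=\cO\otimes{\mathbb Q}$ is a division algebra and $A[p^\infty]=\prod G_\fp$. Write
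$\theta=\theta(A)$.

By the Dieudonn\'e--Manin classification, $G_\fp$ is isogenous over $\overline K$ to
a product of groups $G$ satisfying $G[F^e]=G[p^d]$, where $d/e$ is the slope. Hence
\begin{equation}
\text{the least power of $p$ which kills $G_\fp[F^n]$ is } p^{\,s_\fp n+O(1)}.
\end{equation}

4.1 {\bf Claim:} If $0\neq\alpha\in\cO$ kills $A[F^n]$, then
$\deg\alpha\gg p^{ng/\theta}$.

{\bf Proof:} The completion $\cO_\fp$ is an order in a simple ${\mathbb Q}_p$-algebra,
and it acts on $G_\fp$. So the two-sided ideal generated by any $x\neq0$ contains some
$p^e\cO_\fp$. By Nakayama's lemma, the same $e$ works for all
$y\equiv x\bmod p^{e+1}\cO_\fp$. By compactness, one $e$ works for all
$x\in\cO_\fp\setminus p\cO_\fp$.

Write $\alpha=p^{a_\fp}x$ with such an $x$. The subgroup $G_\fp[F^n]$ is stable under
$\cO_\fp$, so its annihilator is a two-sided ideal. This ideal contains $\alpha$, and
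hence $p^{a_\fp+e}$. By (4), $a_\fp\geq s_\fp n-O(1)$. Since $\ker\alpha$ contains
$\prod G_\fp[p^{a_\fp}]$, we get
$\log_p\deg\alpha\geq n\sum n_\fp s_\fp-O(1)$. \qed

4.2 {\bf Claim:} If $0\neq\alpha\in\cO$ and $P_1\in A(K)$ is not torsion, then
$h(\alpha P_1)\gg(\deg\alpha)^{1/g}$, with a constant independent of $\alpha$ and $P_1$.

{\bf Proof:} Identify the $D$-vector space $A(K)\otimes{\mathbb Q}$ with $D^m$ in such
a way that $A(K)$ maps into $\cO^m$. Let $x\in\cO$ be a non-zero coordinate of $P_1$,
and fix a norm on $D\otimes{\mathbb R}$. The form $h$ is positive definite on
$A(K)\otimes{\mathbb R}$, and $\deg$ is a homogeneous polynomial of degree $2g$ on $D$
[Mi, \S12]. Therefore
$$h(\alpha P_1)\gg\|\alpha x\|^2\gg(\deg\alpha x)^{1/g}\geq(\deg\alpha)^{1/g}.$$
\qed

4.3 To prove (3), we may assume that $P$ is not torsion and that $\lambda(P)\geq c$.
Take the largest $n$ with $cp^n\leq\lambda(P)$, and write $NP=\alpha P_1$ as in
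Theorem 5. The two claims give
$$h(P)\gg(\deg\alpha)^{1/g}\gg p^{n/\theta}\gg\lambda(P)^{1/\theta}.$$

4.4 We next show that (3) is sharp. As the class group of $Z$ is finite, there are
$r\geq1$ and $\pi\in\cO_Z$ such that each $rs_\fp$ is an integer, $\pi$ is a unit away
from $p$, and $\pi/p^{rs_\fp}$ is a unit at each $\fp$. Then $\deg\pi=p^{rg/\theta}$.
By (4) there is an $e$ such that
\begin{equation}
p^e\pi^m\ \text{ kills }\ A[F^{rm}]\qquad\text{for all }m\geq1.
\end{equation}
Since $\deg\pi=|N_{Z/{\mathbb Q}}\pi|^{2g/[Z:{\mathbb Q}]}$ [Mi, \S12], Minkowski's
theorem gives a non-zero $\alpha_m\in p^e\pi^m\cO_Z$ with all conjugates
$\ll p^{rm/(2\theta)}$. Fix a non-torsion $P_1\in A(K)$ with $\lambda(P_1)\geq1$. Then
$\alpha_mP_1\neq0$, and by (2) and (5),
$$\lambda(\alpha_mP_1)\geq p^{rm},\qquad h(\alpha_mP_1)\ll p^{rm/\theta}.$$
Together with (3), this proves Theorem 3(3).

4.5 It remains to prove Theorem 3(1). We have $\sum n_\fp=2g$ and $s_\fp\leq1$, so
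$\theta\geq1/2$. Also $\sum\dim G_\fp=g$ and $n_\fp s_\fp\geq\dim G_\fp$, with equality
exactly when $G_\fp$ has a single slope. So $\theta\leq1$. If $A$ is isogenous to a
constant variety, the example in 0.1 and (3) force $\theta=1$.

Suppose that some $G_\fp$ has more than one slope. The denominator of $s_\fp$ is at most
$g$. Indeed the slopes $s$ and $1-s$ occur in $A[p^\infty]$ with equal multiplicity,
and $s_\fp=1/2$ can happen here only if $g\geq2$. Therefore
$n_\fp s_\fp\geq\dim G_\fp+1/g$, and $\theta\leq g^2/(g^2+1)$.

Suppose finally that every $G_\fp$ has a single slope, so that $\deg\pi=p^{rg}$. We show
that $A$ is isogenous over $\overline K$ to a constant variety. By (5),
$$H=\sum_{m\geq1}\pi^m\bigl(A[F^{rm}]\bigr)$$
is a subgroup scheme of $A[p^e]$, and $\pi H\subset H$. Put $A'=A/H$. The inverse image
in $A$ of $A'[F^r]$ is
$$(F^r)^{-1}\bigl(H^{(p^r)}\bigr)=A[F^r]+\sum_{m\geq1}\pi^m\bigl(A[F^{r(m+1)}]\bigr),$$
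and $\pi$ maps this into $H$. So the endomorphism $\pi$ of $A'$ factors through $F^r$.
The two isogenies have the same degree, whence $A'^{(p^r)}\cong A'$. An abelian variety
has finitely many polarizations of a given degree up to automorphisms [Mi, \S18]. So the
moduli point of $A'$, with any polarization, has finite orbit under Frobenius. Thus
$A'_{\overline K}$ is defined over $\Fpbar$. \qed

\section{Approximation to subvarieties}

5.0 We return to the setting of 0.0, and assume that $A$ has no isotrivial factor. By
the Lang--N\'eron theorem, $\Gamma=A(K)$ is finitely generated and $h$ is positive
definite on $\Gamma\otimes{\mathbb R}$ [Co]. We use Hrushovski's theorem in the
following form.

\begin{thm}
{\rm [H]} Let $Y$ be an irreducible closed subvariety of $A_{K^s}$. Suppose that for
every $n$ some coset of $p^nA(K^s)$ in $A(K^s)$ meets $Y$ in a Zariski dense set. Then
$Y$ is a translate of an abelian subvariety.
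\end{thm}

This is the form in which the Mordell--Lang conjecture is proved in [H]; see Lemma 6.2
there. (Over a saturated extension of $K^s$, a coset of the group of infinitely
$p$-divisible points meets $Y$ densely, and that group is one-based. See also [BBP].)

5.1 The following consequence is essentially in [H, \S6]. We include a proof.

{\bf Claim:} There is a closed $Y\subset X$, which over $K^s$ is a finite union of
translates of abelian subvarieties, such that $\lambda_X(P)\ll1+\lambda_Y(P)$ for
$P\in\Gamma$.

{\bf Proof:} The Zariski closures of the sets $X(K^s)\cap(\Gamma+p^nA(K^s))$ are defined
over $K$ and decrease with $n$. So they equal a fixed $Y$ for all $n\geq m$, say. As
$\Gamma/p^n\Gamma$ is finite, Theorem 6 applies to every component of $Y_{K^s}$.

Write $P=\gamma+p^mQ$, with $Q\in\Gamma$ and $\gamma$ in a fixed finite set. Let
$X_\gamma$ be the scheme-theoretic inverse image of $X$ under $Q\mapsto\gamma+p^mQ$, and
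let $X'_\gamma$ be the reduced closure of $X_\gamma(K^s)$. This map sends $X'_\gamma$
into $Y$. So
$$\lambda_X(P)=\lambda_{X_\gamma}(Q)+O(1),\qquad
\lambda_{X'_\gamma}(Q)\leq\lambda_Y(P)+O(1).$$
Greenberg's theorem [G] gives constants $a,b$ such that, whenever
$\lambda_{X_\gamma}(Q)\geq aj+b$, the point $Q$ is congruent modulo $t^j$ to a point
$Q'\in X_\gamma(K_v)$. Since $K_v/K$ is separable, the Zariski closure of $Q'$ over $K$
is geometrically reduced, so its $K^s$-points are dense. Hence $Q'\in X'_\gamma(K_v)$.
This shows that $\lambda_{X_\gamma}(Q)\ll1+\lambda_{X'_\gamma}(Q)$. \qed

5.2 Pass to a finite separable extension over which $Y=\bigcup(y_i+A_i)$, with the
points $y_i$ and the abelian subvarieties $A_i$ rational. Let $\rho_i:A\to A/A_i$ be the
quotient maps. For $P\in\Gamma$ outside $X$, the points $P_i=\rho_i(P-y_i)$ are non-zero,
and
$$\lambda_X(P)\ll1+\sum_i\lambda_0(P_i),\qquad h(P_i)\ll1+h(P).$$
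The simple factors of $A/A_i$ are among those of $A$. For finite $k$, the bound (3) now
proves Theorem 3(2), and with Theorem 3(1) it proves Theorem 1. For algebraically closed
$k$, it remains to prove Theorem 1 for $X=\{0\}$. We do so by specialization.

5.3 {\bf Claim:} Let $k$ be algebraically closed, and let $B/K$ be an abelian variety
with $B[\ell]\subset B(K)$, for a prime $\ell\geq3$ different from $p$. If
$B(K)[\ell^\infty]$ is finite, then $B$ has no isotrivial factor.

{\bf Proof:} Homomorphisms of abelian varieties over $K$ are defined over $K^s$. So an
isotrivial factor makes the submodule of $T_\ell B$ consisting of the vectors with finite
Galois orbit non-zero. This submodule is saturated. The Galois group acts on it through a
finite group, and trivially modulo $\ell$. As $\ell\geq3$, the action is trivial. So
$B(K)[\ell^\infty]$ is infinite. \qed

5.4 Let $k$ be algebraically closed. Extend $K$ so that $A[\ell]\subset\Gamma$, and choose
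$m\geq2$ such that $\ell^{m-1}$ kills $\Gamma[\ell^\infty]$. Let $U\subset C$ be a
non-empty open set of good reduction. Consider the finite \'etale covers $\cA_U[\ell^m]$
and $[\ell]^{-1}(\gamma)$ of $U$, where $\gamma$ runs over representatives of
$\Gamma/\ell\Gamma$.

Spread out $C$, $v$, $U$, the group scheme $\cA$, generators of $\Gamma$, and the
connected components of these covers over a finitely generated subring of $k$. After
localizing, all the components have geometrically irreducible fibres. Take a closed point
$s$ of the base. We obtain an abelian variety $A_s$ over a global function field $K_s$, a
place of $K_s$, and a homomorphism $P\mapsto P_s$ from $\Gamma$ to $A_s(K_s)$. Congruences
modulo powers of the ideal of $v$ persist under specialization. So, with $\lambda$ defined
by the N\'eron model as in 1.0, we have $\lambda(P_s)\geq\lambda(P)$.

The covers acquire no new sections over $\Fpbar K_s$. For the first cover, this means that
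$A_s(\Fpbar K_s)[\ell^\infty]$ is killed by $\ell^{m-1}$. So $A_s$ has no isotrivial factor,
by 5.3. For the others, it means that $P_s\in\ell A_s(K_s)$ implies $P\in\ell\Gamma$. Let
$\Delta$ be the kernel of specialization. A point of $\Delta$ is thus $\ell P'$ with
$P'\in\Gamma$, and after adding a point of $A[\ell]$ we have $P'\in\Delta$. So
$\Delta=\ell\Delta$, and $\Delta$ is finite.

Now $P\mapsto h(P_s)$ is a quadratic form on $\Gamma$, so $h(P_s)\ll h(P)$. For
$P\notin\Delta$, the case of finite constant fields gives
$$\lambda(P)\leq\lambda(P_s)\ll1+h(P_s)^{g^2/(g^2+1)}\ll1+h(P)^{g^2/(g^2+1)}.$$
This completes the proof of Theorem 1. \qed

\section{Integral points and points of bounded degree}

6.0 We prove Theorem 2, starting with $S$-integers. The complement of an affine open
$W\subset A$ is a divisor $X$. Its stabilizer is finite, since $W$ contains no complete
curve, so $X$ is ample. Take $m$ with $mX$ very ample, and a basis $f_0=1,f_1,\dots$ of
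$H^0(A,\cO(mX))$. The $f_j$ are polynomials in the coordinates on $W$. So for $S$-integral
$P$, the places outside $S$ contribute a bounded amount to the Weil height
$$h_{mX}(P)=\sum_w\deg(w)\max_j\bigl(-w(f_j(P))\bigr).$$
At $w\in S$ the maximum is $m\lambda_X(P)+O(1)$, computed at $w$. Theorem 1 gives
$$h(P)\ll1+h_{mX}(P)\ll1+h(P)^{g^2/(g^2+1)}.$$
So $h(P)$ is bounded, and by 5.0 there are finitely many such $P$.

6.1 For the first statement of Theorem 2, enlarge $R$ to a smooth finitely generated
$\Fpbar$-domain over which $A$ is an abelian scheme with constant $\ell$-torsion. The group
$A(L)$ is finitely generated, by Lang--N\'eron. Embed $\Spec R$ in an affine space and cut
it by $\dim R-1$ generic hyperplanes, over the algebraic closure $k$ of the field generated
by their coefficients. By Bertini's theorem [J, Th.~6.3], we get a smooth affine curve $C^0$
over $k$ which dominates $\Spec R$, and every connected finite \'etale cover of $\Spec R$
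remains connected over $C^0$. With $K=k(C^0)$, it follows that
$A(K)[\ell^\infty]=A(L)[\ell^\infty]$ is finite. By 5.3, $A_K$ has no isotrivial factor. As
$R\subset\cO(C^0)$, we conclude by 6.0. \qed

6.2 Section 4 of [KTV] deals with approximation by algebraic points of bounded degree, and
obtains bounds linear in the height. Below the gonality we get a power saving. Extend $v$,
and with it the local heights, to $\overline K$.

\begin{thm}
Let $Y/K$ be a smooth projective geometrically connected curve of genus $g\geq1$ whose
Jacobian has no isotrivial factor; for example, suppose that its KS map has maximal rank.
Let $h\geq0$ be a height on $Y$ for an ample divisor, let $\beta\in Y(\overline K)$, and let
$r$ be less than the gonality of $Y_{\overline K}$. Then
$$\lambda_\beta(P)\ll1+h(P)^{g^2/(g^2+1)}$$
for all $P\neq\beta$ in $Y(\overline K)$ with $[K(P):K]\leq r$.
\end{thm}

{\bf Proof:} We may assume that $\beta\in Y(K)$. Let $P$ have degree $d\leq r$, and let
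$P_1,\dots,P_d$ be its conjugates, with multiplicity. No divisor of degree $d$ moves in a
pencil. So $E\mapsto E-d\beta$ is a closed immersion of the symmetric power $Y^{(d)}$ into
the Jacobian. Let $X$ be the image of $\beta+Y^{(d-1)}$. Its pull-back to $Y^d$ is
$\sum{\rm pr}_i^*\beta$. The $K$-rational point $Q=\sum(P_i-\beta)$ is not on $X$, and
$$\lambda_X(Q)=\sum\lambda_\beta(P_i)+O(1)\geq\lambda_\beta(P)+O(1),\qquad h(Q)\ll1+h(P).$$
Apply Theorem 1. \qed

\section{Remarks and questions}

7.0 We have $\theta(A)=1/2$ exactly when every $G_\fp$, for every simple factor, has a
multiplicative part. This holds under Voloch's hypotheses, since an \'etale $G_\fp$ has
infinitely many separable points. It also holds if $\End A_{\overline K}={\mathbb Z}$ and the
$p$-rank is positive. But the exponent $1/2$ is false in general. An abelian threefold with
slopes $1/3$ and $2/3$ is simple. If it is not isogenous to a constant variety, there is a
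single $G_\fp$ by 4.5, and $\theta=3/4$. Such threefolds exist, because their Newton stratum
has infinite monodromy [CO].

7.1 The hypothesis of Theorem 2 cannot be weakened. Let $f:A\to A_0\times A_1$ be an isogeny,
with $A_0\neq0$ defined over ${\mathbb F}_q$, and choose $f'$ with $ff'=N$. Take affine open
sets $W_0\subset A_0$, defined over ${\mathbb F}_q$, and $W_1\subset A_1$, containing $0$.
After enlarging $R$, take a non-constant $Q\in A_0(L)$ with $NQ\in W_0$. Let $Q_j$ be its
images under the powers of the Frobenius endomorphism. The infinitely many points
$f'(Q_j,0)$ of the affine set $f^{-1}(W_0\times W_1)$ have their coordinates in one finitely
generated ring.

7.2 Is the exponent in Theorem 3 also correct when $k$ is not algebraic over
${\mathbb F}_p$? Specialization can enlarge $Z$, so 5.4 does not give this directly. Also,
our bounds concern finitely many places at a time. When $X$ has codimension at least two,
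Vojta's conjecture predicts a bound for the sum of $\lambda_X$ over all places. We do not know
whether that bound holds for every $A$ with no isotrivial factor.

\section{Kodaira--Spencer and isotrivial factors}

8.0 We end with the fact used in 0.2 and 6.2. The KS map of a curve is that of its Jacobian,
so it suffices to treat abelian varieties.

{\bf Claim:} If $KS:H^0(A,\Omega^1_{A/K})\to H^1(A,\cO_A)\otimes\Omega^1_{K/k}$ is injective,
then $A$ has no isotrivial factor.

{\bf Proof:} We work over $K^s$. Suppose that $f:A\to A_0$ is a non-zero homomorphism, with
$A_0$ defined over $\overline k$. If $df=0$, then $f=f_1\circ F$ with $f_1:A^{(p)}\to A_0$.
Write $A_0=A_0'^{(p)}$, with $A_0'$ defined over $\overline k$. Homomorphisms of abelian
varieties descend through purely inseparable extensions. So $f_1=f'^{(p)}$ for some
$f':A\to A_0'$, and $f=F\circ f'$. A non-zero homomorphism cannot kill every $A[F^n]$, so after
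finitely many such steps we may assume that $df\neq0$. Then $f^*\eta\neq0$ for some invariant
form $\eta$ on $A_0$ defined over $\overline k$. By functoriality,
$KS(f^*\eta)=f^*KS(\eta)=0$. \qed

\begin{thebibliography}{BBM}

\bibitem[BBM]{BBM} P. Berthelot, L. Breen, W. Messing, {\em Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, 1982.

\bibitem[BBP]{BBP} F. Benoist, E. Bouscaren, A. Pillay, On function field Mordell--Lang and Manin--Mumford, arXiv:1404.6710.

\bibitem[BD]{BD} F. Benoist, F. Delon, Questions de corps de d\'efinition pour les vari\'et\'es ab\'eliennes en caract\'eristique positive, J. Inst. Math. Jussieu 7 (2008).

\bibitem[Bu]{Bu} A. Buium, The $abc$ theorem for abelian varieties, Internat. Math. Res. Notices (1994).

\bibitem[BV1]{BV1} A. Buium, J. F. Voloch, Integral points of abelian varieties over function fields of characteristic zero, Math. Ann. 297 (1993).

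\bibitem[BV2]{BV2} A. Buium, J. F. Voloch, Lang's conjecture in characteristic $p$: an explicit bound, Compositio Math. 103 (1996).

\bibitem[CO]{CO} C.-L. Chai, F. Oort, Monodromy and irreducibility of leaves, Ann. of Math. 173 (2011).

\bibitem[Co]{Co} B. Conrad, Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem, Enseign. Math. 52 (2006).

\bibitem[D]{D} M. D'Addezio, Parabolicity conjecture of $F$-isocrystals, Ann. of Math. 198 (2023).

\bibitem[dJ]{dJ} A. J. de Jong, Crystalline Dieudonn\'e module theory via formal and rigid geometry, Publ. Math. IH\'ES 82 (1995).

\bibitem[F]{F} G. Faltings, Diophantine approximation on abelian varieties, Ann. of Math. 133 (1991).

\bibitem[FC]{FC} G. Faltings, C.-L. Chai, {\em Degeneration of abelian varieties}, Springer, 1990.

\bibitem[G]{G} M. J. Greenberg, Rational points in Henselian discrete valuation rings, Publ. Math. IH\'ES 31 (1966).

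\bibitem[H]{H} E. Hrushovski, The Mordell--Lang conjecture for function fields, J. Amer. Math. Soc. 9 (1996).

\bibitem[He]{He} D. Helm, An ordinary abelian variety with an \'etale self-isogeny of $p$-power degree and no isotrivial factors, Math. Res. Lett. 29 (2022).

\bibitem[J]{J} J.-P. Jouanolou, {\em Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.

\bibitem[KT]{KT} K. Kato, F. Trihan, On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$, Invent. Math. 153 (2003).

\bibitem[KTV]{KTV} M. Kim, D. S. Thakur, J. F. Voloch, Diophantine approximation and deformation, Bull. Soc. Math. France 128 (2000); arXiv:math/9906218.

\bibitem[KYZ]{KYZ} R. Krishnamoorthy, J. Yang, K. Zuo, Constructing abelian varieties from rank 2 Galois representations, arXiv:2208.01999.

\bibitem[M]{M} K. Mahler, On a theorem of Liouville in fields of positive characteristic, Canad. J. Math. 1 (1949).

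\bibitem[MB]{MB} L. Moret-Bailly, {\em Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque 129, 1985.

\bibitem[Mi]{Mi} J. S. Milne, Abelian varieties, in {\em Arithmetic geometry}, Springer, 1986.

\bibitem[MM]{MM} B. Mazur, W. Messing, {\em Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370, 1974.

\bibitem[P]{P} Positivity of Hodge bundles and rigidity of modular morphisms in positive characteristic, preprint, arXiv:2612.10067.

\bibitem[R]{R} D. R\"ossler, On the group of purely inseparable points of an abelian variety defined over a function field of positive characteristic II, Algebra Number Theory 14 (2020); arXiv:1702.07142.

\bibitem[Si]{Si} J. H. Silverman, Arithmetic distance functions and height functions in Diophantine geometry, Math. Ann. 279 (1987).

\bibitem[V1]{V1} J. F. Voloch, Explicit $p$-descent for elliptic curves in characteristic $p$, Compositio Math. 74 (1990).

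\bibitem[V2]{V2} J. F. Voloch, Diophantine approximation on abelian varieties in characteristic $p$, Amer. J. Math. 117 (1995).

\bibitem[Voj]{Voj} P. Vojta, {\em Diophantine approximations and value distribution theory}, Lecture Notes in Math. 1239, 1987.

\bibitem[Y]{Y} X. Yuan, Positivity of Hodge bundles of abelian varieties over function fields, Compositio Math. 157 (2021).

\end{thebibliography}

\end{document}
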